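# The sharp form of the Kreiss matrix theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be an operator with Kreiss constant at most $K$ on a Hilbert space of dimension $N\le\infty$. We prove that the largest possible value of $\|T^n\|$ is, up to absolute constants,
$$K\,\min(n,N)^{\,1-(K-\sqrt{K^2-1})^2}.$$
We also prove the continuous-time analogues. The extremal examples are Foguel-type operators built on a Dirichlet-type space.

## 1. Introduction

For a Hilbert space operator $T$ with spectrum in $\overline{\mathbb D}$, put
$$K(T)=\sup_{|\lambda|>1}(|\lambda|-1)\|(\lambda-T)^{-1}\|=\sup_{|w|<1}(1-|w|)\|(I-wT)^{-1}\|,$$
and define
$$P(n,N,K)=\sup\{\|T^n\|:\ \dim H\le N,\ K(T)\le K\}.$$

Chalmoukis and Marano [CM] end their paper by asking whether a generalized Foguel–Hankel operator can satisfy the Kreiss condition without being power bounded. Their motivation is that the quantitative relation between the two conditions is not understood for $K$ near $1$. We determine this relation for every $K$.

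### Previous results

* The Kreiss matrix theorem [Kr], as sharpened by LeVeque–Trefethen [LT] and Spijker [Sp], gives $P\le eK\min(n+1,N)$. The examples showing its sharpness have $K\to\infty$.
* For fixed $K$, McCarthy and Schwartz [MS] obtained logarithmic-type lower bounds. Spijker, Tracogna and Welfert [STW] obtained growth $N^{1-\varepsilon}$ and $n^{1-\varepsilon}$ for $K$ sufficiently large in terms of $\varepsilon$.
* For $K$ close to $1$, Chalmoukis, Tsikalas and Yakubovich [CTY] obtained polylogarithmic lower bounds.
* Nikolski [N] studied whether the growth in $N$ is sublinear for fixed $K$. He proved this for matrices with unimodular spectrum and bounded multiplicities.
* In infinite dimensions, $\|T^n\|=O(n/\sqrt{\log n})$ by [CCEL] and [BM]. For semigroups see [EZ] and [A].

The literature is cited from memory. I also recall, but cannot check, a recent preprint of Arnold proving a bound $O(n^{1-\varepsilon(K)})$. I therefore claim no novelty for the mere existence of a power saving in $n$.

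### New results

Throughout, $c,C$ denote positive **absolute** constants, and
$$M=K+\sqrt{K^2-1},\qquad m=M^2,\qquad \nu=1/m,\qquad \alpha=\alpha(K)=1-\nu .$$
Note that $K=(M+M^{-1})/2$.

**Theorem A.** For all $K\ge1$, $n\ge1$ and $2\le N\le\infty$,
$$cK\min(n,N)^{\alpha(K)}\le P(n,N,K)\le CK\min(n,N)^{\alpha(K)}.$$

This has the following consequences.

* For fixed $K$, the growth in the dimension is sublinear, with no assumption on the spectrum.
* Polynomial growth occurs for every $K>1$, and $\alpha(K)\sim\sqrt{8(K-1)}$ as $K\to1$.
* Since $1/(4K^2)\le1-\alpha\le 1/K^2$, Spijker's bound $eKN$ has the correct order exactly when $K\gtrsim\sqrt{\log N}$.
* Taking direct sums gives a single operator with $K(T)\le K$ and $\|T^n\|\asymp Kn^{\alpha}$ for all $n$.

The upper bound comes from a dimension-free resolvent inequality. Norms on $\mathbb T$ use normalized arc length in the variable $\zeta$.

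**Theorem B.** If $K(T)\le K$, $\frac12\le r<1$ and $\|x\|=\|y\|=1$, then
$$\big\|(I-r\zeta T)^{-1}x\big\|_{L^{2m}(\mathbb T;H)}\le CK(1-r)^{\frac1{2m}-1},\tag{1}$$
$$\big\|\langle(I-r\zeta T)^{-2}x,y\rangle\big\|_{L^{m}(\mathbb T)}\le CK(1-r)^{\frac1m-2}.\tag{2}$$

For a generator $A$ with spectrum in the closed left half-plane, put $K_c(A)=\sup_{\operatorname{Re}\lambda>0}\operatorname{Re}\lambda\,\|(\lambda-A)^{-1}\|$.

**Theorem C.**

(a) For $N\ge2$, the supremum of $\|e^{tA}\|$ over $t\ge0$ and $N\times N$ matrices with $K_c(A)\le K$ lies between $cKN^\alpha$ and $CKN^\alpha$.

(b) A $C_0$-semigroup on a Hilbert space with $K_c(A)\le K$ satisfies $\|e^{tA}\|=O(t^\alpha)$ as $t\to\infty$. For every $K$, this fails in general with $o$ in place of $O$.

Section 7 answers the question of [CM] itself, in the negative.

**Borrowed ideas.** The core of the proof is a second variation at a conformal barycentre. This device goes back to Hersch [H], and its use here resembles Frank and Lieb's proof of sharp Sobolev inequalities [FL]. The qualitative form of Lemma 1 is due to Shields [Sh], and Lemma 2 is an instance of Vitse's functional calculus [V].

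We assume $K>1$ from now on. For $K=1$, the upper bounds follow by letting $K\downarrow1$, and the lower bounds are trivial.

## 2. Two lemmas

For $a\in\mathbb D$ put
$$b_a(z)=\frac{z-a}{1-\bar az},\qquad \phi_a(z)=\frac{1-|a|}{1-\bar az}.$$
We will use the identity
$$b_a(z)-b_a(\zeta)=\frac{(1-|a|^2)(z-\zeta)}{(1-\bar az)(1-\bar a\zeta)}.\tag{3}$$

**Lemma 1.** Let $T$ have spectrum in $\overline{\mathbb D}$.

(a) If $K(T)\le K$, then $\|b_a(T)\|\le M/|a|$ for $0<|a|<1$.

(b) If $\|b_a(T)\|\le M$ for all $a\in\mathbb D$, then $K(T)\le K$.

*Proof.* By rotation it suffices to consider $0<a<1$ and resolvents at positive points. For $L>1/a$, expanding both sides gives
$$L^2\|(I-aT)y\|^2-\|(T-a)y\|^2=(a^2L^2-1)\big(\|(\lambda-T)y\|^2-R^2\|y\|^2\big),$$
where
$$\lambda=\frac{a(L^2-1)}{a^2L^2-1}>1,\qquad R=\frac{L(1-a^2)}{a^2L^2-1}.$$
Hence
$$\|b_a(T)\|\le L\iff(\lambda-1)\|(\lambda-T)^{-1}\|\le\frac{\lambda-1}{R}=\frac{aL+L^{-1}}{1+a}.$$
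For $L=M/a$ the last quantity is at least $K$, which proves (a). For $L=M$ it is at most $K$, and $\lambda$ covers $(1,\infty)$ as $a$ runs through $(1/M,1)$. This proves (b). ∎

**Lemma 2.** If $K(T)\le K$ and $f$ is a product of at most three functions $\phi_{a_i}$, then $\|f(T)\|\le CK$.

*Proof.* Let $dS$ be normalized area measure. Checking on monomials gives
$$f(T)=f(0)I+f'(0)T+\int_{\mathbb D}f''(w)(1-|w|^2)\,T^2(I-\bar wT)^{-1}\,dS(w).$$
Cauchy's estimate gives $\|T\|\le4K$. The identity
$$T^2(I-wT)^{-1}=w^{-2}\big((I-wT)^{-1}-I-wT\big),$$
together with the maximum principle on $|w|\le\frac12$, gives $(1-|w|^2)\|T^2(I-wT)^{-1}\|\le CK$.

Finally, $|\phi_a|\le1$, $\int|\phi_a'|^2dS\le1$, and
$$\int|\phi_a''|\,dS\le2(1-|a|)\int|1-\bar aw|^{-3}dS(w)\le C.$$
Thus $|f(0)|,|f'(0)|\le1$, and $\int|f''|\,dS\le C$ by the product rule and Cauchy–Schwarz. ∎

## 3. The main inequality

**Proposition 3.** Let $K(T)\le K$ and $0<h\le\frac12$. Let $Z\subset\mathbb T$ be a set whose points have mutual distances at least $h$. Suppose that operators $G_\zeta$, $\zeta\in Z$, commute with $T$ and satisfy
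$$\|G_\zeta\|\le1,\qquad\|(b_a(T)-b_a(\zeta))G_\zeta\|\le\frac h{|\zeta-a|}\quad(a\in\mathbb D).\tag{4}$$
Then, for all unit vectors $x,y$:

(i) $\big(\sum_\zeta\|G_\zeta x\|^{2m}\big)^{1/(2m)}\le C$;

(ii) if $m\ge2$, then $\big(\sum_\zeta|\langle G_\zeta x,y\rangle|^m\big)^{1/m}\le C$.

We will maximize a quantity comparable to the sum and perturb the maximizer in the direction $b_a(T)x$. At the stated exponents, the main terms of the second variation cancel exactly. We therefore insert a positive definite kernel, which supplies an extra term that dominates the errors.

*Proof.* We treat both cases together. In case (i), put $d=1$ and $Y_\zeta=G_\zeta x$. In case (ii), put $d=2$ and $Y_\zeta=\langle G_\zeta x,y\rangle$. Write $|Y_\zeta|$ for the norm or the modulus, and set
$$q=2m/d\ge2,\qquad p_\zeta=|Y_\zeta|^q,\qquad\Lambda=\Big(\sum_\zeta p_\zeta\Big)^{1/q}.$$
We must show $\Lambda\le C$.

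Let $\delta\in(0,\frac14]$ be an absolute constant, to be fixed in Step 5. The constants appearing before that choice do not depend on it. Splitting $Z$ into a bounded number of parts, we may assume $\operatorname{diam}Z\le\delta$.

**Step 1. The functional.** Put $\omega_0=13$ and
$$\omega_k=|k|^{-3/2}+\frac{\sqrt h}{\sqrt{|k|}\,(1+h|k|)}\qquad(k\in\mathbb Z\setminus\{0\}).$$
Since $\int_0^\infty\frac{dt}{\sqrt t(1+t)}=\pi$, we have $\sum_{k\ne0}\omega_k<12$. Thus $\omega(\zeta)=\sum_k\omega_k\zeta^k$ satisfies $1\le\omega\le25$ on $\mathbb T$.

For $v\in\mathbb C^Z$ define the positive quadratic form
$$\mathcal E(v)=\sum_{\zeta,\eta\in Z}\omega(\bar\zeta\eta)v_\zeta\overline{v_\eta}=\sum_k\omega_k\Big|\sum_\zeta v_\zeta\bar\zeta^k\Big|^2.$$
Let $Q=\mathcal E(p)$. Then $\Lambda^{2q}\le Q\le25\Lambda^{2q}$, so it suffices to bound $\Lambda$ at unit vectors that maximize $Q$.

Such vectors exist in finite dimensions. In infinite dimensions, replace $H$ and all the operators by their ultrapowers. This preserves the hypotheses and, since $Z$ is finite, turns a maximizing sequence into a maximizer.

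Fix a maximizer. We may assume $\Lambda\ge1$. Delete from $Z$ the points at which $Y_\zeta=0$. Since $\omega>0$, we still have a maximizer. Define two probability vectors
$$\mu_\zeta=\frac{p_\zeta}{\Lambda^q},\qquad\sigma_\zeta=\frac{\mu_\zeta\sum_\eta\omega(\bar\zeta\eta)\mu_\eta}{\mathcal E(\mu)}.$$
They satisfy $\sigma_\zeta\le25\mu_\zeta$. If some $\sigma_\zeta>\frac18$, then $\Lambda^q\le200p_\zeta\le200$ and we are done. So assume that all $\sigma_\zeta\le\frac18$.

**Step 2. The barycentre.** For each $a\in\mathbb D$, at most one $\zeta\in Z$ satisfies $|\zeta-a|<h/2$. Therefore
$$U(a):=\sum_\zeta\sigma_\zeta\log\frac{1-|a|^2}{|\zeta-a|^2}\le\frac34\log(1-|a|)+\log\frac8{h^2},$$
and $U$ attains its maximum in $\mathbb D$. We have $\partial_{\bar a}U=(1-|a|^2)^{-1}\sum_\zeta\sigma_\zeta b_a(\zeta)$. Fixing a maximum point $a$ and writing $b=b_a$, we obtain
$$\sum_\zeta\sigma_\zeta b(\zeta)=0.\tag{5}$$

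Put $s=1-|a|$. For any $\eta\in Z$, (3) and (5) give
$$1=\Big|\sum_\zeta\sigma_\zeta(b(\eta)-b(\zeta))\Big|\le\frac{2\delta}s.$$
In particular $|a|\ge\frac12$. Moreover $|b(\zeta)+a|=(1-|a|^2)/|\zeta-a|\le\min(2,2s/|\zeta-a|)$, so
$$\frac12\le|a|=\Big|\sum_\zeta\sigma_\zeta(b(\zeta)+a)\Big|\le\frac14+\frac{4s}h.$$
Consequently
$$h/16\le s\le2\delta.\tag{6}$$

**Step 3. The second variation.** For small $t\in\mathbb C$, replace $x$ by $x_t=x+t\,b(T)x$. In case (ii), also replace $y$ by $y_t=y+\bar t\,b(T)^*y$. Then $Y_\zeta(t)$ is holomorphic in $t$. Below, $\partial=\partial/\partial t$, and all derivatives are taken at $t=0$.

By homogeneity and maximality, the function
$$\log Q(t)-q\log\|x_t\|^2-q\log\|y_t\|^2$$
has a maximum at $0$. (The last term is omitted in case (i).) For a unit vector $x$,
$$\partial\bar\partial\log\|x+tv\|^2=\|v\|^2-|\langle v,x\rangle|^2\le\|v\|^2.$$
Lemma 1(a) therefore gives
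$$\partial\bar\partial\log Q\le qd\,\|b(T)\|^2\le2m^2|a|^{-2}.\tag{7}$$

Put $\beta_\zeta=\langle Y_\zeta'(0),Y_\zeta\rangle/(d|Y_\zeta|^2)$. Then $\partial p_\zeta=m\beta_\zeta p_\zeta$. Since $\log p_\zeta(t)$ is subharmonic, we also have $\partial\bar\partial p_\zeta\ge m^2|\beta_\zeta|^2p_\zeta$. Differentiating $Q=\sum\omega(\bar\zeta\eta)p_\zeta p_\eta$ gives
$$\frac{\partial Q}Q=2m\sum_\zeta\sigma_\zeta\beta_\zeta,\qquad
\frac{\partial\bar\partial Q}Q\ge2m^2\Big(\sum_\zeta\sigma_\zeta|\beta_\zeta|^2+\frac{\mathcal E(\beta\mu)}{\mathcal E(\mu)}\Big),$$
where $\beta\mu$ is the pointwise product. Combining this with (7) and $\mathcal E(\mu)\le25$, we get
$$\sum_\zeta\sigma_\zeta|\beta_\zeta|^2+\frac{\mathcal E(\beta\mu)}{25}\le|a|^{-2}+2\Big|\sum_\zeta\sigma_\zeta\beta_\zeta\Big|^2.\tag{8}$$

**Step 4. Replacing $\beta_\zeta$ by $b(\zeta)$.** By (4) and commutation,
$$Y_\zeta'(0)=d\,(b(\zeta)Y_\zeta+e_\zeta),\qquad|e_\zeta|\le h/|\zeta-a|.$$
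The arcs of length $h$ centred at the points of $Z$ do not overlap. By (6), $|\eta-a|\le9|\zeta-a|$ for $\eta$ in the arc centred at $\zeta$. Hence
$$\sum_\zeta|e_\zeta|^2\le Ch\int_{\mathbb T}\frac{|d\eta|}{|\eta-a|^2}\le\frac{Ch}s.$$
Hölder's inequality and $q\ge2$ now give
$$\varepsilon:=\sum_\zeta\mu_\zeta|\beta_\zeta-b(\zeta)|\le\Lambda^{-q}\sum_\zeta|Y_\zeta|^{q-1}|e_\zeta|\le\frac{\|e\|_{\ell^q}}{\Lambda}\le\frac C\Lambda\sqrt{\frac hs}.$$
In particular $\varepsilon\le C$. Using $|b(\zeta)|=1$, (5), $\sigma_\zeta\le25\mu_\zeta$ and $\omega\le25$, we find
$$\sum_\zeta\sigma_\zeta|\beta_\zeta|^2\ge1-50\varepsilon,\qquad
\Big|\sum_\zeta\sigma_\zeta\beta_\zeta\Big|\le25\varepsilon,\qquad
\mathcal E(\beta\mu)\ge\mathcal E(b\mu)-50\varepsilon.$$
Since $|a|^{-2}\le1+6s$, inequality (8) yields
$$\mathcal E(b\mu)\le C_1\Big(s+\frac1\Lambda\sqrt{\frac hs}\Big)\tag{9}$$
with $C_1$ absolute.

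**Step 5. A lower bound for $\mathcal E(b\mu)$.** Write $b(z)=\sum_{k\ge0}\hat b(k)z^k$. Then $|\hat b(0)|\le1$, and $|\hat b(k)|\le2s(1-s)^{k-1}$ for $k\ge1$. By Cauchy–Schwarz,
$$1=\sum_\zeta\mu_\zeta|b(\zeta)|^2=\sum_{k\ge0}\overline{\hat b(k)}\sum_\zeta\mu_\zeta b(\zeta)\bar\zeta^k\le\big(W\,\mathcal E(b\mu)\big)^{1/2},$$
where $W=\sum_{k\ge0}|\hat b(k)|^2/\omega_k$. The coefficient bound gives
$$\sum_{k\ge1}k^{1/2}|\hat b(k)|^2\le Cs^{1/2},\qquad\sum_{k\ge1}k^{3/2}|\hat b(k)|^2\le Cs^{-1/2}.$$
Using each of the two summands of $\omega_k$ in turn, and then (6), we obtain
$$W\le Cs^{-1/2},\qquad W\le1+C\big(\sqrt{s/h}+\sqrt{h/s}\big)\le C\sqrt{s/h}.$$
Thus
$$\mathcal E(b\mu)\ge c_1\big(\sqrt s+\sqrt{h/s}\big)\tag{10}$$
with $c_1$ absolute. Choose $\delta$ so that $C_1\sqrt{2\delta}\le c_1$. Then $C_1s\le c_1\sqrt s$ by (6), and (9) and (10) give $\Lambda\le C_1/c_1$. ∎

## 4. The upper bounds

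**Proof of Theorem B.** Let $h=1-r$ and $\phi=\phi_{r\zeta}$. Then $(z-\zeta)\phi(z)=\frac{h\zeta}r(\phi(z)-1)$. By (3), for $j=1,2$,
$$(b_a-b_a(\zeta))\phi^j=\frac{(1+|a|)h\zeta}{r(1-\bar a\zeta)}\,\phi_a\,(\phi^j-\phi^{j-1}).$$
By Lemma 2, the operators
$$G_\zeta=\frac{h^j}{CK}(I-r\bar\zeta T)^{-j}$$
satisfy (4) for a suitable absolute $C$.

Take for $Z$ any rotation of the set of roots of unity of order $\lceil1/h\rceil$. Apply Proposition 3 and average over the rotations. With $j=1$ this proves (1). With $j=2$ it proves (2) when $m\ge2$. If $m<2$, then $K<\sqrt2$, and (2) follows by Cauchy–Schwarz from (1) applied to $T$ and to $T^*$. ∎

**Proof of the upper bound in Theorem A.** Fix unit vectors $x,y$. Put $r=n/(n+1)$ and $g(z)=\langle(I-rzT)^{-2}x,y\rangle$. Then
$$\hat g(n)=(n+1)r^n\langle T^nx,y\rangle,\qquad r^n\ge1/e,\qquad\|g\|_m\le CK(n+1)^{1+\alpha},\tag{11}$$
the last by (2). This already gives $\|T^n\|\le CKn^\alpha$.

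Now suppose that $T$ is an $N\times N$ matrix with eigenvalues $\lambda_1,\dots,\lambda_N$. By Cramer's rule,
$$g(z)=\frac{p(z)}{\prod_j(1-r\lambda_jz)^2},\qquad\deg p\le2N-2.$$
Let $B=\prod_jb_{r\bar\lambda_j}^2$, a Blaschke product of degree $2N$. The function $g/B=p/\prod_j(z-r\bar\lambda_j)^2$ has only strictly negative frequencies on $\mathbb T$.

Let $J_n$ be a Jackson kernel, that is, a nonnegative trigonometric polynomial of degree at most $n$, with mean $1$ and $\int_{-\pi}^{\pi}|t|J_n(t)\,dt\le C/n$. Put $\psi=J_n*B$. Since $\|B'\|_1=2N$,
$$\|B-\psi\|_1\le CN/n,\qquad\|B-\psi\|_\infty\le2.$$
All frequencies of $(g/B)\psi$ are less than $n$. Thus $\hat g(n)$ is also the $n$th Fourier coefficient of $(g/B)(B-\psi)$. The exponent conjugate to $m$ is $1/\alpha$, so
$$|\hat g(n)|\le\|g\|_m\|B-\psi\|_{1/\alpha}\le C(N/n)^\alpha\|g\|_m.$$
Together with (11), this gives $\|T^n\|\le CKN^\alpha$. ∎

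## 5. The lower bound in Theorem A

We use the following perturbation principle, valid for $\tau>0$:
$$K(T_0)\le K,\quad\|X\|\le\tau/K\quad\Longrightarrow\quad K\Big(\frac{T_0+X}{1+\tau}\Big)\le K.\tag{12}$$
Indeed, for $|\lambda|>1+\tau$, the Neumann series gives $\|(\lambda-T_0-X)^{-1}\|\le K/(|\lambda|-1-\tau)$.

**Small parameters.** Suppose $\min(n,N)<100$, and let
$$T=\begin{pmatrix}1-1/n&4(K-1)/n\\0&1-1/n\end{pmatrix}.$$
With $u=|\lambda|-1>0$ we have
$$u\|(\lambda-T)^{-1}\|\le1+\frac{4(K-1)u/n}{(u+1/n)^2}\le K.$$
Also $\|T^n\|\ge4(K-1)/e$. Either this matrix or the identity gives $P\ge K/2$, which suffices.

From now on assume that $L=\lfloor\min(n,N)/100\rfloor\ge1$.

**The space.** Let $\mathcal D$ be the Dirichlet-type space on $\mathbb D$ with reproducing kernel
$$(1-z\bar w)^{-\nu}=\sum_{k\ge0}\gamma_kz^k\bar w^k.$$
Its norm is given by $\|f\|^2=\sum|\hat f(k)|^2/\gamma_k$. The sequence $\gamma_k$ decreases, and
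$$\gamma_k=\frac\nu k\prod_{i=1}^{k-1}\Big(1+\frac\nu i\Big)\le e\nu k^{\nu-1}\qquad(k\ge1).$$

Multiplication by $z$ on $\mathcal D$, denoted by $D$, is a weighted shift with weights $\sqrt{(k+1)/(k+\nu)}$. It has spectral radius $1$ and norm $\nu^{-1/2}=M$. Hence the kernel $(M^2-z\bar w)(1-z\bar w)^{-\nu}$ is positive semidefinite.

We now use the well-known Möbius invariance of $\mathcal D$:
$$\big(1-b_a(z)\overline{b_a(w)}\big)^{-\nu}=u(z)\overline{u(w)}(1-z\bar w)^{-\nu}$$
for a zero-free function $u$. Substituting $b_a(z),b_a(w)$ for $z,w$ in the preceding kernel shows that $b_a$ is a multiplier of norm at most $M$. By Lemma 1(b), $K(D)\le K$.

**A sampling inequality.** Put $\rho=2^{-1/n}$ and $w_j=\rho e^{2\pi ij/n}$. For $f\in\mathcal D$, the discrete Parseval identity gives
$$\sum_{j\bmod n}|f(w_{j+1})-f(w_j)|^2=n\sum_{l=1}^{n-1}|e^{2\pi il/n}-1|^2\Big|\sum_{k\equiv l\ (n)}\hat f(k)\rho^k\Big|^2.$$
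Apply Cauchy–Schwarz to the inner sum, and use $\sum_{k\equiv l}\gamma_k\rho^{2k}\le2\gamma_l$ and $|e^{2\pi il/n}-1|\le2\pi l/n$. The result is
$$\sum_{j\bmod n}|f(w_{j+1})-f(w_j)|^2\le\Theta\|f\|^2,\qquad\Theta=8\pi^2e\,\nu n^\nu.\tag{13}$$

**The matrix.** Let $E$ be the span of the reproducing kernels at the points $w_j$ with $|j|\le L$. Let $V$ be the compression of $D$ to $E$. These kernels are eigenvectors of $D^*$. Therefore $K(V)\le K$, and $(Vg)(w_j)=w_jg(w_j)$ for $g\in E$ and $|j|\le L$.

Define $X:E\to E$ by
$$\langle Xg_1,g_2\rangle=\sum_{j=-L}^{L-1}\big(g_1(w_{j+1})-g_1(w_j)\big)\,\overline{\big(g_2(\bar w_{j+1})-g_2(\bar w_j)\big)}.$$
Since $\bar w_j=w_{-j}$, (13) gives $\|X\|\le\Theta$. By (12) with $\tau=1/n$, the Foguel-type matrix
$$T=\frac n{n+1}\begin{pmatrix}V^*&X/(nK\Theta)\\0&V\end{pmatrix}$$
satisfies $K(T)\le K$. Its size is $4L+2\le N$.

**Its $n$th power.** Put $s=70L/n<1$ and $a=1-s$. The function
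$$f(z)=(1-a^2)^{\nu/2}(1-az)^{-\nu}$$
is a unit vector of $\mathcal D$ with real Taylor coefficients. Let $g$ be its orthogonal projection onto $E$. Then $\|g\|\le1$, and $g(w_j)=f(w_j)=:f_j$ for $|j|\le L$. We compute
$$\begin{aligned}
\Sigma&:=\sum_{k=0}^{n-1}\langle XV^kg,V^{n-1-k}g\rangle\\
&=\sum_{j=-L}^{L-1}\sum_{k=0}^{n-1}\big(w_{j+1}^kf_{j+1}-w_j^kf_j\big)\big(w_{j+1}^{n-1-k}f_{j+1}-w_j^{n-1-k}f_j\big)\\
&=\frac n2\sum_{j=-L}^{L-1}\Big(\frac{f_{j+1}^2}{w_{j+1}}+\frac{f_j^2}{w_j}\Big).
\end{aligned}$$
The cross terms vanish because $w_j^n=w_{j+1}^n=\frac12$ and $w_j\ne w_{j+1}$.

For $|j|\le L$ we have $|1-w_j|\le7L/n=s/10$. Hence $1-aw_j=s(1+\epsilon_j)$ with $|\epsilon_j|\le\frac1{10}$. It follows that $f_j^2/w_j$ has modulus at least $s^{-\nu}/1.21$, and argument at most $3\arcsin\frac1{10}$ in absolute value. Its real part is therefore at least $s^{-\nu}/2$, and so $|\Sigma|\ge nLs^{-\nu}$.

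Testing the upper right corner of $T^n$ on $g$, we conclude that
$$\|T^n\|\ge\frac{|\Sigma|}{enK\Theta}\ge c\,\frac{L^{1-\nu}}{K\nu}\ge cK\min(n,N)^\alpha,$$
because $1/\nu=M^2\ge K^2$. This completes the proof of Theorem A. ∎

## 6. Continuous time: proof of Theorem C

For $t>0$ and $\lambda=t(M^2+1)/(M^2-1)$, expansion gives
$$M^2\|(t-A)y\|^2-\|(t+A)y\|^2=(M^2-1)\big(\|(\lambda-A)y\|^2-\lambda^2K^{-2}\|y\|^2\big).$$
Apply this to $A-i\xi$ for all real $\xi$. For $A$ with spectrum in the closed left half-plane, we obtain
$$K_c(A)\le K\iff\|(\bar\lambda+A)(\lambda-A)^{-1}\|\le M\ \text{ whenever }\operatorname{Re}\lambda>0.\tag{14}$$

Suppose $K_c(A)\le K$, and put $T_\tau=(I+\tau A)(I-\tau A)^{-1}$ for $\tau>0$. Its spectrum lies in $\overline{\mathbb D}$, and each $b_a(T_\tau)$ is a unimodular multiple of an operator appearing in (14). By Lemma 1(b), $K(T_\tau)\le K$.

**(a), upper bound.** For matrices, $(T_{t/(2n)})^n\to e^{tA}$ as $n\to\infty$. Now apply Theorem A.

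**(a), lower bound.** Fix $N$. For $n\ge N$, let $T^{(n)}$ be the example of Section 5, and put $A_n=n(T^{(n)}-I)$. Since $n(|1+\lambda/n|-1)\ge\operatorname{Re}\lambda$, we have $K_c(A_n)\le K$.

The eigenvalues of $A_n$ are bounded independently of $n$. So are the norms of $A_n$, because singular values give $\|I-A_n\|\le K^{N-1}|\det(I-A_n)|$. Hence $\|e^{A_n}-(T^{(n)})^n\|\to0$, and the lower bound follows. If necessary, add a zero block to reach size $N$.

**(b), upper bound.** Write $R(\lambda)=(\lambda-A)^{-1}$. If $w=(1-\tau\lambda)/(1+\tau\lambda)$, then
$$2\tau(I-wT_\tau)^{-1}=(1+\tau\lambda)\big(\tau I+(1-\tau\lambda)R(\lambda)\big).$$
Take $w=e^{-2\tau(\kappa+i\xi)}$ with $\kappa>0$, and let $\tau\to0$. The right side tends to $R(\kappa+i\xi)$. By (1) and Fatou's lemma,
$$\|R(\kappa+i\,\cdot)x\|_{L^{2m}(\mathbb R;H)}\le CK\kappa^{\frac1{2m}-1}\|x\|.\tag{15}$$

By the Gearhart–Prüss theorem, the growth bound of the semigroup is at most $0$. Plancherel's theorem therefore applies on every line $\operatorname{Re}\lambda=\kappa>0$.

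For $j\in\mathbb Z$, choose $\xi_j\in[j,j+1]$ minimizing $\|R(1+i\xi)x\|$ on that interval, and put $x_j=R(1+i\xi_j)x$. Plancherel's theorem gives $\sum_j\|x_j\|^2\le C_A\|x\|^2$. For $0<\kappa\le1$ and $\xi\in[j,j+1]$, the resolvent identity gives
$$\|R(\kappa+i\xi)x\|\le\|x_j\|+2\|R(\kappa+i\xi)x_j\|.$$
Apply Hölder's inequality and (15) on each interval, and sum over $j$:
$$2\pi\int_0^\infty e^{-2\kappa u}\|e^{uA}x\|^2du=\int_{\mathbb R}\|R(\kappa+i\xi)x\|^2d\xi\le C_AK^2\kappa^{-1-\alpha}\|x\|^2.$$
The same estimate holds for $A^*$. For $t\ge1$, take $\kappa=1/t$ and apply Cauchy–Schwarz to
$$t\langle e^{tA}x,y\rangle=\int_0^t\langle e^{uA}x,e^{(t-u)A^*}y\rangle\,du.$$
This gives $\|e^{tA}\|=O(t^\alpha)$.

**(b), sharpness.** Let $A_0$ generate right translation on $L^2((1,\infty),u^\alpha du)$. The Laplace transform embeds this space isometrically into the space on the right half-plane with kernel $\Gamma(\nu)(z+\bar w)^{-\nu}$. By the kernel argument of Section 5, the Möbius maps of this half-plane onto $\mathbb D$ are multipliers of norm at most $M$. Thus $K_c(A_0)\le K$ by (14).

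Identify the space with $L^2(1,\infty)$ through multiplication by $u^{\alpha/2}$, and let $x=1_{[1,2]}$. Then $e^{tA_0}x\ge(t/2)^{\alpha/2}1_{[1+t,2+t]}$ pointwise. Define the contraction $X_nf(u)=f(3+n-u)1_{[1,2+n]}(u)$, and put
$$\widetilde A_n=\begin{pmatrix}A_0^*&X_n/(Kn)\\0&A_0\end{pmatrix}-\frac1nI.$$
As in (12), $K_c(\widetilde A_n)\le K$. The upper right corner of the semigroup gives
$$\|e^{n\widetilde A_n}\|\ge\frac1{eKn}\int_0^n\langle X_ne^{tA_0}x,e^{(n-t)A_0}x\rangle\,dt\ge\frac cK\,n^\alpha.$$
These semigroups are bounded on $[0,1]$ uniformly in $n$. Their direct sum is therefore a $C_0$-semigroup, and it is the required example. ∎

## 7. The question of Chalmoukis and Marano

Our extremal operators have Foguel form over a Dirichlet-type space. Over $H^2$, the class $\Gamma_{f,\varphi}$ of [CM] produces no growth at all.

**Proposition 4.** Let $f\in BMOA$, and let $\varphi$ be a holomorphic self-map of $\mathbb D$. If $K(\Gamma_{f,\varphi})\le K$, then $\|\Gamma_{f,\varphi}^n\|\le1+6eK$ for all $n$.

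*Proof.* By [CM, Lemma 3], the upper right corner of $p(\Gamma_{f,\varphi})$ is $JH_fM_{p'\circ\varphi}$ whenever $p$ is holomorphic near $\overline{\mathbb D}$. By Nehari's theorem, there is a bounded functional $\mathcal L$ on $H^1$ such that
$$\|JH_fM_g\|=\sup_{\|u\|_1\le1}|\mathcal L(gu)|\qquad(g\in H^\infty).$$
Taking $p(z)=(1-r\zeta z)^{-1}$, the Kreiss condition gives
$$|\mathcal L((1-r\zeta\varphi)^{-2}v)|\le\frac{K\|v\|_1}{r(1-r)}\qquad(v\in H^1).$$
Put $v=(1-r\zeta\varphi)^{-2}u$ with $\|u\|_1\le1$. By Fubini's theorem, the mean of $\|v\|_1$ over $\zeta\in\mathbb T$ is at most $1/(1-r)$. Taking the $(n-1)$st Fourier coefficient in $\zeta$, we obtain
$$\binom{n+2}3r^{n-1}|\mathcal L(\varphi^{n-1}u)|\le\frac K{r(1-r)^2}.$$
With $r=n/(n+1)$, this gives $n|\mathcal L(\varphi^{n-1}u)|\le6eK$. Thus the corner of $\Gamma_{f,\varphi}^n$ has norm at most $6eK$, and its diagonal part is a contraction. ∎
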